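\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ot}{\otimes}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\red}[1]{\|#1\|_{\mathrm{red}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\fix}{fix}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Area}{Area}

\title[Unoriented field theory and random covers]{Unoriented topological quantum field theory and random covers of hyperbolic orbifolds}
\author{Claude}
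\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study uniformly random finite covers of closed hyperbolic surfaces that may be nonorientable and may have cone points. Using the unoriented topological quantum field theory of the symmetric group, we prove that the associated permutation representations converge strongly. In particular almost every cover of large degree has no new Laplace eigenvalue below $\frac14-\eps$.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with random finite covers of a closed hyperbolic orbifold $\cO=\Gamma\backslash\bH^2$. Here $\Gamma$ is any discrete cocompact group of isometries containing no reflection, so $\cO$ is a closed surface, orientable or not, with finitely many cone points. Following Liebeck and Shalev \cite{LS} we call $\Gamma$ a \emph{cocompact Fuchsian group} even when it reverses orientation. A cover of degree $n$ with a numbered fibre is a homomorphism $\psi\colon\Gamma\to S_n$, and we draw $\psi$ uniformly at random. Let $\pi_n$ be the resulting representation of $\Gamma$ on the vectors in $\bC^n$ with coordinate sum zero. One says that $\pi_n$ \emph{converges strongly} if, for every $X\in\bC[\Gamma]$, the norm $\|\pi_n(X)\|$ tends in probability to the norm $\red X$ of $X$ on $\ell^2(\Gamma)$.

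For free groups the cycle structure of $\psi(\gamma)$ was found by Nica \cite{Nica}. Strong convergence was proved by Bordenave and Collins \cite{BC}, and again by Chen, Garza-Vargas, Tropp and van Handel \cite{CGTV}, who introduced the polynomial method. Hide and Magee \cite{HM} showed how it leads to spectral gaps of surfaces. The study of closed orientable surfaces began with Magee and Puder \cite{MP}, who found the limit of the expected number of fixed points of $\psi(\gamma)$. Limit laws followed in work of Puder and Zimhoni \cite{PZ} and Maoz \cite{Maoz}, and the relative spectral gap $\frac3{16}-\eps$ in work of Magee, Naud and Puder \cite{MNP}. Magee, Puder and van Handel \cite{MPV} then proved strong convergence and obtained the optimal gap $\frac14-\eps$, to which Hide, Macera and Thomas \cite{HMT} added a rate.

These results on closed surfaces rest on the tiled surfaces of \cite{MP}, which are adapted to a single relator that is a product of commutators. They do not cover nonorientable surfaces or cone points. The extreme case is a triangle group, which has no handles at all. Puder and Zimhoni raised the question of extending the theory to other groups, Fuchsian groups among them. Liebeck and Shalev had counted the covers and shown that most are connected, but to our knowledge both the cycle statistics and strong convergence have remained open for these groups.

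Our starting point is the notion of an unoriented topological quantum field theory (TQFT), which Turaev and Turner \cite{TT} used to define link homology for diagrams on surfaces. The covers of a surface are counted by such a theory. This frees us from any particular presentation of $\Gamma$: we can cut $\cO$ along the closed geodesic of $\gamma$ and evaluate the pieces, whether or not they are orientable. The result is a sum over labellings of the pieces by irreducible representations of $S_n$. The new observation is that the Cauchy--Schwarz inequality at each crossing, weighted by the angles there, combines with the Gauss--Bonnet formula. A piece of area $2\pi a$ labelled by a representation of dimension $d$ then contributes essentially at most $d^{-a}$.

The paper is arranged as follows. In Section~\ref{sec:tqft} we describe the extended Frobenius algebra of $S_n$, derive the state sum, and collect the estimates on $S_n$ that we need. In Section~\ref{sec:area} we bound the state sum by areas and deduce a Poisson law for short cycles. In Section~\ref{sec:strong} we combine these bounds with the polynomial method to reach our main result.

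\medskip
\noindent{\bf Theorem \ref{thm:main}.}
{\sl Let $\Gamma$ be a cocompact Fuchsian group, possibly with torsion and possibly containing orientation-reversing elements. Let $\psi$ be uniformly distributed in $\Hom(\Gamma,S_n)$. Then for every $X\in\bC[\Gamma]$,
\[
\|\pi_n(X)\|\longrightarrow\red X\quad\text{in probability as }n\to\infty.
\]}

The optimal spectral gap follows as Corollary~\ref{cor:gap}. The last two subsections treat nonorientable surfaces and triangle groups as examples.

Throughout, $C$ and $c$ denote positive constants whose values may change from line to line. They depend only on $\Gamma$ unless we say otherwise.

\section{The unoriented field theory of the symmetric group}\label{sec:tqft}

Let $G=S_n$. Its irreducible representations are indexed by the partitions $\lambda$ of $n$, and each is realised by real orthogonal matrices. We write $\lambda$ also for the representation, $d_\lambda$ for its dimension and $\chi_\lambda$ for its character.

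\subsection{The extended Frobenius algebra}

An \emph{extended Frobenius algebra} is a commutative Frobenius algebra with an involution $\phi$ and an element $\theta$ such that $\phi(\theta v)=\theta v$ for all $v$ and $m(\phi\ot\Id)\Delta(1)=\theta^2$. These algebras classify unoriented $(1+1)$--dimensional TQFTs \cite{TT}. The involution reverses a circle and $\theta$ is the value of the M\"obius band. The example we need goes back to Frobenius and Schur; see also \cite{AN}.

Give the centre of $\bR[G]$ the counit $\epsilon$ that takes the coefficient of the identity and divides it by $|G|$.

\begin{prop}\label{prop:efa}
With $\phi=\Id$ and $\theta=\sum_{g}g^2$, the centre of $\bR[G]$ is an extended Frobenius algebra. The element $\theta$ acts on $\lambda$ by the scalar $|G|/d_\lambda$, and $\sum_{g,h}[g,h]=\theta^2$.
\end{prop}

\begin{proof}
Since $\lambda$ is real, the Frobenius--Schur theorem gives $\sum_g\chi_\lambda(g^2)=|G|$. This determines the action of $\theta$. The primitive idempotent $e_\lambda$ has counit $d_\lambda^2/|G|^2$, so $m\Delta(1)=\sum_\lambda e_\lambda/\epsilon(e_\lambda)=\theta^2$. Finally $\sum_h hgh^{-1}$ acts on $\lambda$ by $|G|\chi_\lambda(g)/d_\lambda$. By orthogonality of characters, $\sum_{g,h}[g,h]$ therefore acts by $|G|^2/d_\lambda^2$.
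\end{proof}

Thus a handle has the same value as two crosscaps, and the theory sees a connected surface only through its boundary and its Euler characteristic.

\begin{lem}\label{lem:face}
Let $S$ be a compact connected surface, orientable or not, with $q\geq1$ boundary circles, each with a base point and a direction. Consider principal $G$--bundles over $S$ trivialised at the base points. The number of isomorphism classes with boundary holonomies $g_1,\dots,g_q$ is
\[
|G|^{-\chi(S)}\sum_\lambda d_\lambda^{\chi(S)}\chi_\lambda(g_1)\cdots\chi_\lambda(g_q).
\]
\end{lem}

\begin{proof}
The formula is unchanged if some $g_j$ is inverted, so we may choose the directions. Write $\chi(S)=2-q-k$. We must count the solutions of
\[
g_1(h_2g_2h_2^{-1})\cdots(h_qg_qh_q^{-1})\,w=1,
\]
where $w$ is a product of $k$ squares or of $k/2$ commutators. By Proposition~\ref{prop:efa} the sum of the values of $w$ is $\theta^k$ in both cases. The coefficient of the identity in an element of $\bR[G]$ is given by $|G|^{-1}\sum_\lambda d_\lambda\chi_\lambda$. Substituting the scalars found above gives the formula.
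\end{proof}

\subsection{Curves on an orbifold}

The group $\Gamma$ has a presentation
\[
\Gamma=\langle x_1,\dots,x_k,y_1,\dots,y_s\mid y_1^{m_1},\dots,y_s^{m_s},\,r\rangle
\]
with $m_i\geq2$. Here $r=y_1\cdots y_s\,x_1^2\cdots x_k^2$ if $\cO$ is nonorientable, and $r=y_1\cdots y_s[x_1,x_2]\cdots[x_{k-1},x_k]$ otherwise. The area of $\cO$ is $2\pi A$, where
\[
A=k-2+\sum_i\Bigl(1-\frac1{m_i}\Bigr)>0 .
\]
Let $\Sigma$ be the underlying closed surface. We mark the cone points $p_1,\dots,p_s$ and one further point $p_0$, and we obtain $\Sigma^\circ$ by removing small discs around the marked points. Then $\pi_1\Sigma^\circ$ is free on the $x_i$ and $y_i$. The loop $y_i$ surrounds $p_i$, and $r$ surrounds $p_0$.

We write $\bE$ for the mean over $\Hom(\Gamma,G)$. We write $\bE^\circ$ for the mean over those $\psi\colon\pi_1\Sigma^\circ\to G$ with $\psi(y_i)^{m_i}=1$ for all $i$; under $\bE^\circ$ the images of the generators are independent. For a function $W$ of $\psi$ put
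\[
\br W_\lambda=d_\lambda\,\bE^\circ\bigl[W\,\chi_\lambda(\psi(r))\bigr].
\]
The character $\sum d_\lambda\chi_\lambda$ is supported at the identity, and so
\begin{equation}\label{eq:E}
\bE[W]=\frac1{Z_n}\sum_\lambda\br W_\lambda,\qquad\text{where } Z_n=\sum_\lambda\br 1_\lambda .
\end{equation}
Let $\omega_i(\lambda)$ be the mean of $\chi_\lambda(g)/d_\lambda$ over the solutions of $g^{m_i}=1$. Proposition~\ref{prop:efa} gives
\begin{equation}\label{eq:one}
\br1_\lambda=d_\lambda^{2-k}\,\omega_1(\lambda)\cdots\omega_s(\lambda).
\end{equation}

\begin{defn}
A \emph{curve system} is a nonempty finite family of smoothly immersed circles $c_1,\dots,c_q$ in $\Sigma$ that miss the marked points and have only transverse double points. Each $c_i$ is coloured by a real orthogonal representation $V_i$ of $G$. The function of the system is $W(\psi)=\prod_i\chi_{V_i}(\psi(c_i))$.
\end{defn}

We regard a curve system as a graph. Its vertices are the double points, together with one bivalent vertex on each circle that has no double point. Cutting $\Sigma$ along the graph gives compact connected surfaces with corners, which we call \emph{faces}. They need not be discs or orientable.

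A \emph{labelling} assigns a partition $\lambda_f$ of $n$ to each face $f$, and we write $d_f$ for its dimension. If an edge $e$ has colour $V$ and its two sides have labels $\lambda$ and $\lambda'$, we put $N_e=\dim(\lambda\ot V\ot\lambda')^G$ and fix an orthonormal basis of this space. A \emph{state} is a labelling together with a basis vector $\xi_e$ for each edge.

Given a state and a vertex $v$, take a copy of $\xi_e$ for each half-edge at $v$. The tensor factors fall into pairs, because each side of an edge continues around a corner and each curve continues straight across $v$. Contracting each pair with the inner product gives a real number $\br v$. No orientation enters this definition.

The following is a version of the state sum for Wilson loops in two-dimensional gauge theory; compare Witten \cite{Witten}.

\begin{prop}\label{prop:state}
Let $W$ be the function of a curve system. Then
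\[
\br W_\lambda=\sum\ \prod_f\Bigl(d_f^{\chi(f)}\prod_{i\geq1,\ p_i\in f}\omega_i(\lambda_f)\Bigr)\prod_v\br v ,
\]
where the sum is over the states in which the face containing $p_0$ has label $\lambda$.
\end{prop}

\begin{proof}
Put $\delta_0=d_\lambda\chi_\lambda$, and $\delta_i=\sum_\mu d_\mu\omega_i(\mu)\chi_\mu$ for $i\geq1$. The function $\delta_i$ is the density of the uniform measure on the solutions of $g^{m_i}=1$ with respect to the uniform measure on $G$. Hence $\br W_\lambda$ is the mean, over all of $\Hom(\pi_1\Sigma^\circ,G)$, of $W$ times the values of the $\delta_i$ on the loops around the $p_i$.

Let the graph have $U$ vertices and $E$ edges. We may equally take the mean over the $|G|^{U-\chi(\Sigma^\circ)}$ bundles on $\Sigma^\circ$ that are trivialised at the vertices. Such a bundle consists of an element $g_e\in G$ for each edge and, for each face $f$, a bundle on $f^\circ=f\cap\Sigma^\circ$ with the boundary holonomies $g_\beta$ prescribed by the $g_e$. Here $\beta$ runs over the boundary circles of $f$.

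Apply Lemma~\ref{lem:face} to $f^\circ$ and average over the holonomy around each $p_i\in f$ against $\delta_i$. By orthogonality of characters each marked point contributes a factor $d_f$, which turns $d_f^{\chi(f^\circ)}$ into $d_f^{\chi(f)}$. In addition a cone point contributes $\omega_i(\lambda_f)$, and $p_0$ forces $\lambda_f=\lambda$. The powers of $|G|$ cancel because $\chi(\Sigma^\circ)=U-E+\sum\chi(f^\circ)$. For each labelling it remains to find the mean, over independent uniform $g_e$, of
\[
W\cdot\prod_f\prod_{\beta\subset\partial f}\chi_{\lambda_f}(g_\beta).
\]

Write each character as the trace of a product of matrices. Running backwards along an edge transposes an orthogonal matrix, so its two indices stay attached to the same two ends of the edge. Each $g_e$ thus occurs exactly through its matrix on $\lambda\ot V\ot\lambda'$, where now $\lambda,\lambda'$ are the labels on the sides of $e$. The mean of this matrix is the orthogonal projection $\sum\xi_e\ot\xi_e$ onto the invariants. Placing one factor at each end of $e$ and contracting gives $\sum\prod_v\br v$.
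\end{proof}

\begin{lem}\label{lem:vertex}
At a bivalent vertex $|\br v|\leq1$. At a double point let the corners, in cyclic order, have angles $\alpha_1,\dots,\alpha_4$ and labels of dimensions $d_1,\dots,d_4$. Then
\[
|\br v|\leq\prod_{j=1}^4 d_j^{-(\pi-\alpha_j)/2\pi}.
\]
\end{lem}

\begin{proof}
At a bivalent vertex $\br v$ is an inner product of unit vectors.

At a double point let $\lambda_1,\dots,\lambda_4$ be the labels and $V,V'$ the colours. The two tensors bordering the first corner are equivariant maps $T\colon\lambda_1\to\lambda_4\ot V$ and $T'\colon\lambda_1\to V'\ot\lambda_2$ of Hilbert--Schmidt norm one. By Schur's lemma $T^*T=d_1^{-1}\Id$. Their contraction along $\lambda_1$ is therefore a vector of norm $d_1^{-1/2}$ in $\lambda_4\ot V\ot V'\ot\lambda_2$. The other two tensors, contracted along $\lambda_3$, give a vector of norm $d_3^{-1/2}$ in the same space, and $\br v$ is the inner product of the two vectors. Hence $|\br v|\leq(d_1d_3)^{-1/2}$.

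In the same way $|\br v|\leq(d_2d_4)^{-1/2}$. We have $\alpha_1=\alpha_3$ and $\alpha_2=\alpha_4=\pi-\alpha_1$. The lemma follows on taking the geometric mean of the two bounds with weights $\alpha_2/\pi$ and $\alpha_1/\pi$.
\end{proof}

\subsection{Estimates in the symmetric group}

We use two published results. The first is due to Liebeck and Shalev \cite[Theorem 1.1]{LS}: for every $a>0$,
\begin{equation}\label{eq:LS}
\sum_\lambda d_\lambda^{-a}\longrightarrow2\qquad\text{as } n\to\infty .
\end{equation}
The second is due to M\"uller and Schlage-Puchta \cite[Theorem B]{MS}: for fixed $m$ and $\eps>0$, all large $n$ and all $\lambda$, the mean of $|\chi_\lambda(g)|$ over the solutions of $g^m=1$ is at most $d_\lambda^{1/m+\eps}$. Thus for $n\geq n_0(\eps)$,
\begin{equation}\label{eq:MS}
|\omega_i(\lambda)|\leq d_\lambda^{-(1-1/m_i)+\eps}.
\end{equation}

The \emph{depth} $\dep\lambda$ is $n$ minus the length of the longest row or column of $\lambda$. For a fixed partition $\mu$ let $\mu[n]=(n-|\mu|,\mu_1,\mu_2,\dots)$. This representation is contained in $(\bR^n)^{\ot|\mu|}$, so $d_\lambda\leq n^{\dep\lambda}$ for all $\lambda$.

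\begin{lem}\label{lem:tail}
If $B\geq1$ is an integer and $n\geq B^4$, then $\sum_{\dep\lambda>B}d_\lambda^{-A/2}\leq Cn^{-AB/16}$.
\end{lem}

\begin{proof}
Let $\dep\lambda>B$. After transposing we may assume that the first row has length $l\geq\sqrt n$. Choose a subdiagram consisting of this row and $B$ more boxes. To fill it, put $1,\dots,B$ at the start of the first row and choose any $B$ of the remaining $l$ numbers for the lower rows. Hence $d_\lambda\geq\binom lB\geq(l/B)^B\geq n^{B/4}$. Now apply \eqref{eq:LS} with $a=A/4$.
\end{proof}

\begin{lem}\label{lem:nbr}
Let $V\subset(\bR^n)^{\ot b}$ and $N(\lambda,\lambda')=\dim(\lambda\ot V\ot\lambda')^G$. Then $\sum_{\lambda'}N(\lambda,\lambda')$ is at most $n^{2b}$, and it is also bounded in terms of $b$ and $\dep\lambda$ alone. If $N(\lambda,\lambda')\neq0$, then $d_{\lambda'}\leq n^bd_\lambda$ and $\dep\lambda'\leq\dep\lambda+b$.
\end{lem}

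\begin{proof}
By the branching rule, the constituents of $\lambda\ot(\bR^n)^{\ot b}$ correspond to the sequences of $b$ moves starting at $\lambda$, where a move removes a box and then adds one. A move can be made in at most $n^2$ ways, and in a number of ways bounded in terms of the depth. It changes the depth by at most one. The bound on $d_{\lambda'}$ holds because $\lambda'\subset\lambda\ot V$.
\end{proof}

Now fix $m\in\{m_1,\dots,m_s\}$. Let $\tau_n^+$ be the number of solutions of $g^m=1$ in $S_n$, and let $\tau_n^-$ be the sum of their signs. The exponential generating functions are $\exp P^\pm(w)$, where $P^\pm(w)=\sum_{d\mid m}(\pm1)^{d-1}w^d/d$. Put $R=n^{1/m}$ and
\[
I_j^\pm(n)=\int_{|u|\leq\pi\sqrt n}\exp\Bigl(P^\pm\bigl(Re^{iu/\sqrt n}\bigr)-P^+(R)-i(n-j)\frac u{\sqrt n}\Bigr)\,du .
\]
Writing $(n)_j=n(n-1)\cdots(n-j+1)$, we have by Cauchy's formula
\begin{equation}\label{eq:ratio}
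\frac{\tau^\pm_{n-j}}{\tau^+_n}=\frac{n^{j/m}}{(n)_j}\,\frac{I_j^\pm(n)}{I_0^+(n)}.
\end{equation}
An asymptotic expansion of $\tau_n^+$ is known \cite{Muller}. We need one with uniform error terms.

\begin{lem}\label{lem:cone}
{\rm(i)} The numbers $I_j^\pm(n)$ are bounded uniformly in $j$ and $n$. For fixed $j$, $I_j^+(n)$ tends to a positive limit independent of $j$.

{\rm(ii)} For $J\geq2$ and $j\leq J$ there is a polynomial $p$ of degree at most $CJ$ such that $|I_j^\pm(n)-p(n^{-1/2m})|\leq n^{-J}$ for all $n\geq J^C$.

{\rm(iii)} If $m$ is odd then $I_j^-=I_j^+$. If $m$ is even then $I_j^-(n)\to0$.
\end{lem}

\begin{proof}
Write $\alpha=u/\sqrt n$. If $m$ is odd then $P^-=P^+$. If $m$ is even, the real part of the exponent in $I_j^-$ is at most
\[
-R(1-\cos\alpha)-n(1+\cos m\alpha)/m\leq-cR,
\]
so all the claims about $I^-_j$ hold, with $p=0$.

It remains to treat $I_j^+$. With $z=n^{-1/2m}$ the exponent is
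\[
\Phi(z,u)=\sum_{d\mid m}\frac{e^{idz^mu}-1}{d\,z^{2d}}-\frac{iu}{z^m}+ijz^mu .
\]
Its real part is at most $-R(1-\cos\alpha)-n(1-\cos m\alpha)/m$. This is at most $-cu^2$ when $|\alpha|\leq\pi/m$, and at most $-cR$ when $\pi/m\leq|\alpha|\leq\pi$. Let $g(z,u)$ be the integrand, extended by zero to all $u\in\bR$. Then $|g|\leq C\exp(-c|u|^{2/m})$, which gives the uniform bound in (i).

A proper divisor of $m$ is at most $m/2$, so $\Phi$ is an entire function of $z$. We have $\Phi(0,u)=-mu^2/2+i\kappa u$, where $\kappa=1$ for even $m$ and $\kappa=0$ for odd $m$. By dominated convergence $I_j^+(n)\to\int e^{\Phi(0,u)}du>0$.

Put $\rho=(1+j)^{-1}(1+|u|)^{-3}$. On the complex disc $|z|\leq\rho$ we have $|\Phi(z,u)-\Phi(0,u)|\leq C$. Hence the coefficient $g_l(u)$ of $z^l$ in $e^\Phi$ has modulus at most $Ce^{-u^2}\rho^{-l}$. It follows that for $z=n^{-1/2m}$ and every $K\geq1$,
\[
\Bigl|g(z,u)-\sum_{l<K}g_l(u)z^l\Bigr|\leq C\Bigl(\frac{2z}\rho\Bigr)^K\exp(-c|u|^{2/m}).
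\]
Indeed, for $z\leq\rho/2$ this is the usual bound on the Taylor remainder, and for $z>\rho/2$ we bound each term on the left separately. Integrating over $u$, we find that $I_j^+(n)$ differs from a polynomial in $z$ of degree less than $K$ by at most $(CK(1+j))^{CK}z^K$. Taking $K=4mJ$, so that $z^K=n^{-2J}$, proves (ii).
\end{proof}

\begin{cor}\label{cor:Z}
$Z_n$ tends to $2$ if every $m_i$ is odd, and to $1$ otherwise.
\end{cor}

\begin{proof}
In \eqref{eq:one} the trivial representation contributes $1$. The sign representation contributes a product of ratios $\tau_n^-/\tau_n^+$, whose limit is given by Lemma~\ref{lem:cone}. The remaining terms sum to $o(1)$ by \eqref{eq:MS} and \eqref{eq:LS}.
\end{proof}

\section{The state sum and hyperbolic area}\label{sec:area}

We now measure angles in the hyperbolic metric of $\cO$. For a face $f$ of a curve system, let $s_f$ be the number of cone points in $f$ and put
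\[
a_f=\sum_{\text{corners of }f}\frac{\pi-\alpha}{2\pi}+\sum_{i\geq1,\ p_i\in f}\Bigl(1-\frac1{m_i}\Bigr)-\chi(f),
\]
where $\alpha$ is the angle at the corner. Clearly $a_f\geq-1$. The Gauss--Bonnet formula says that
\begin{equation}\label{eq:GB}
2\pi a_f=\Area(f)-\int_{\partial f}\kappa_g ,
\end{equation}
where $\kappa_g$ is the geodesic curvature. The boundary integrals cancel in the sum over all faces, so $\sum_fa_f=A$.

\begin{prop}\label{prop:area}
Let $\eps>0$ and $n\geq n_0(\eps)$. For every curve system and every $\lambda$,
\[
|\br W_\lambda|\leq\sum\ \prod_eN_e\prod_fd_f^{-a_f+s_f\eps},
\]
where the sum is over the labellings in which the face containing $p_0$ has label $\lambda$.
\end{prop}

\begin{proof}
Each labelling carries $\prod_eN_e$ states. Insert Lemma~\ref{lem:vertex} and \eqref{eq:MS} in Proposition~\ref{prop:state} and collect the powers of each $d_f$.
\end{proof}

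We use this inequality twice. The first use is crude but applies to all curves.

\begin{cor}\label{cor:crude}
Suppose a curve system has $E$ edges and its colours are contained in $(\bR^n)^{\ot b}$, where $b\geq1$. Then for $n\geq C$ and all $\lambda$,
\[
|\br W_\lambda|\leq n^{CbE^2}d_\lambda^{-A/2}.
\]
\end{cor}

\begin{proof}
There are at most $2E$ faces, and any two are joined by a chain of adjacent faces. By Lemma~\ref{lem:nbr} at most $n^{4bE}$ labellings contribute. For each of them $\prod N_e\leq n^{2bE}$, and every ratio $d_f/d_\lambda$ lies between $n^{-2bE}$ and $n^{2bE}$. Choose $\eps$ with $s\eps\leq A/2$. The exponents $-a_f+s_f\eps$ then have sum at most $-A/2$. Since $a_f\geq-1$, the sum of their absolute values is at most $2A+4E$.
\end{proof}

The second use is for curves that are nearly geodesic. An element of infinite order in $\Gamma$ is a translation or a glide reflection, and so has an axis.

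\begin{defn}
An element $\gamma\in\Gamma$ is \emph{regular} if it has infinite order and generates the stabiliser of its axis. All other elements are \emph{special}. Regular elements $\gamma_1,\dots,\gamma_q$ are \emph{unrelated} if none is conjugate to another or to the inverse of another.
\end{defn}

Since $\Gamma$ contains no reflection, the stabiliser of an axis acts faithfully on it. The stabiliser is therefore infinite cyclic, or infinite dihedral and generated by half-turns. So a special element is the identity, a rotation, a proper power of an element of infinite order, or a product of two half-turns about points of its axis.

\begin{prop}\label{prop:vanish}
Let $\gamma_1,\dots,\gamma_q$ be unrelated regular elements, where $q\geq1$, and let $\mu^1,\dots,\mu^q$ be nonempty partitions. Then
\[
\bE\Bigl[\prod_i\chi_{\mu^i[n]}(\psi(\gamma_i))\Bigr]\longrightarrow0 .
\]
\end{prop}

\begin{proof}
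By hypothesis, distinct cosets $g\langle\gamma_i\rangle$ give distinct translates of the axes. So the closed geodesics of the $\gamma_i$ meet themselves, one another and the marked points only finitely often. Choose a small embedded disc $D\subset\cO$, free of marked points, that meets these geodesics in a single diameter. Let each half of $D$ have area $2\pi a$.

Given $\eta>0$, make a $C^2$--small perturbation of the geodesics outside $D$, so as to obtain a curve system with $\int|\kappa_g|\leq\pi\eta$. At a cone point this means perturbing a lift to $\bH^2$. Lifts that crossed still cross exactly once, and disjoint lifts stay disjoint. Hence the number of edges is at most some $E$ independent of $\eta$. Colour the $i$--th curve by $\mu^i[n]$ and let $b=\max|\mu^i|$. By \eqref{eq:E} and Corollary~\ref{cor:Z} we must show that $\sum_\lambda\br W_\lambda\to0$.

By Corollary~\ref{cor:crude} and Lemma~\ref{lem:tail} there is a $B$, independent of $\eta$, such that the terms with $\dep\lambda>B$ have sum $o(1)$. We bound the other terms by Proposition~\ref{prop:area}. By Lemma~\ref{lem:nbr}, in a contributing labelling all labels have depth at most $B'=B+2bE$. The number of such labellings and the numbers $N_e$ are thus bounded independently of $n$, and $d_f\leq n^{B'}$ for every $f$.

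By \eqref{eq:GB} we have $a_f\geq\Area(f)/2\pi-\eta_f$, where $\eta_f\geq0$ and $\sum\eta_f\leq\eta$. The diameter of $D$ is coloured by an irreducible representation of dimension greater than one, so the labels on its two sides cannot both be one-dimensional. For large $n$ there is therefore a face of area at least $2\pi a$ with $d_f\geq n-1$. Hence
\[
\prod_fd_f^{-a_f+s_f\eps}\leq(n-1)^{-a}\,n^{B'(\eta+s\eps)}.
\]
This tends to zero if $\eta$ and $\eps$ are chosen so that $B'(\eta+s\eps)<a$.
\end{proof}

\begin{thm}\label{thm:poisson}
Let $\gamma_1,\dots,\gamma_q$ be unrelated regular elements and let $Y_{ij}$ be the number of $j$--cycles of $\psi(\gamma_i)$. As $n\to\infty$, any finitely many of the $Y_{ij}$ converge jointly, in distribution and in moments, to independent Poisson variables with means $1/j$.
\end{thm}

\begin{proof}
For large $n$ the character $\chi_{\mu[n]}$ is a polynomial, independent of $n$, in the numbers of cycles of each length. These character polynomials form a basis of all polynomials in those numbers (see \cite[Section I.7]{Mac}). The coefficient of the trivial character in a given polynomial is its mean on $S_n$ for large $n$, which is its mean for independent Poisson variables with means $1/j$. Expand a monomial in the $Y_{ij}$ in this basis, separately for each $i$. Proposition~\ref{prop:vanish} shows that only the product of the trivial terms survives in the limit. Finally, Poisson variables are determined by their moments.
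\end{proof}

\section{Strong convergence}\label{sec:strong}

We follow the polynomial method of \cite{CGTV}, as extended beyond rational functions in \cite{MPV}. Cone points bring in fractional powers of $n$ and new kinds of special elements, so we give the whole argument.

\subsection{Approximation by polynomials}

Put $M=2m_1\cdots m_s$ and $t=n^{-1/M}$. Let $I^\pm_{i,j}$ be the integral $I_j^\pm$ for $m=m_i$, and put $\Omega_n=Z_n\prod_iI^+_{i,0}(n)$. This tends to a positive limit. For $X\in\bC[\Gamma]$ define
\[
F_X(n)=\frac{\Omega_n}n\,\bE[\Tr\pi_n(X)].
\]
Lengths in $\Gamma$ refer to the generators $x_i$ and $y_i$.

\begin{prop}\label{prop:poly}
For each integer $\ell\geq2$ there is an integer $L\leq\ell^C$ such that, with $Q(t)=\prod_{j<L}(1-jt^M)^{k+s}$, the following holds. For each $\gamma$ of length at most $\ell$ there is a polynomial $P_\gamma$ of degree at most $\ell^C$ with
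\[
|Q(t)F_\gamma(n)-P_\gamma(t)|\leq n^{-\ell}\qquad\text{for all }n\geq\ell^C.
\]
\end{prop}

\begin{proof}
Represent $\gamma$ by a word $w$ of length at most $\ell$, and put $W=\fix\psi(w)-1$. This is the function of a curve with at most $C\ell^2$ edges, coloured by $(n-1,1)$. By \eqref{eq:E},
\[
F_\gamma(n)=t^M\prod_iI^+_{i,0}(n)\sum_\lambda\br W_\lambda .
\]
Let $B$ be a sufficiently large constant multiple of $\ell^4$. By Corollary~\ref{cor:crude} and Lemma~\ref{lem:tail}, omitting the terms with $\dep\lambda>B$ changes $F_\gamma(n)$ by at most $\frac12n^{-\ell}$. The remaining $\lambda$ are the $\mu[n]$ with $|\mu|\leq B$ and their transposes.

Let $\lambda=\mu[n]$. Then $d_\lambda$ is a polynomial in $n$ of degree at most $B$. The Jacobi--Trudi formula writes $\chi_\lambda(g)$ as a signed sum of at most $(B+1)!$ terms. Each term counts the tuples of disjoint $g$--invariant sets of prescribed sizes; these sizes do not depend on $n$ and have sum $b\leq B$. Such a count is the average, over $\sigma$ in a Young subgroup of $S_b$, of the number of injections $\iota\colon\{1,\dots,b\}\to\{1,\dots,n\}$ with $g\iota=\iota\sigma$.

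Take $g=\psi(r)$. We must find the mean under $\bE^\circ$ of the number of such $\iota$, and of the number of pairs consisting of an $\iota$ and a fixed point of $\psi(w)$. As in \cite{Nica}, we sort these according to the part of the Schreier graph of $\psi$ that they use. This part consists of the paths spelled by $r$ from the points $\iota(1),\dots,\iota(b)$, the path spelled by $w$ from the fixed point, and the whole $y_i$--cycle through each $y_i$--edge of these paths. We mark the starting points of the paths.

The resulting marked graph has at most $L=C\ell^4$ vertices and edges. There are at most $L^{CL}$ isomorphism types of such graphs, and the objects of a given type correspond bijectively to the embeddings of that graph in the Schreier graph. Suppose the graph has $v$ vertices, $e_i$ edges labelled $x_i$ and $j_i$ edges labelled $y_i$. Its expected number of embeddings is
\[
(n)_v\prod_{i=1}^k\frac1{(n)_{e_i}}\prod_{i=1}^s\frac{\tau^+_{n-j_i}}{\tau^+_n},
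\]
where the $i$--th ratio is taken for $m=m_i$. Transposing $\lambda$ multiplies $\chi_\lambda(\psi(r))$ by $\prod_i\sgn\psi(y_i)$. This replaces each $\tau^+_{n-j_i}$ by $\pm\tau^-_{n-j_i}$, with a sign determined by the graph.

Now use \eqref{eq:ratio} and note that $Q(t)=((n)_L/n^L)^{k+s}$. The truncated $Q(t)F_\gamma(n)$ becomes a sum of at most $L^{CL}$ terms of the form
\[
\Lambda(t)\prod_iI^\pm_{i,j_i}(n).
\]
Here $\Lambda$ is a Laurent polynomial with exponents between $-CL$ and $CL$, and $|\Lambda(t)|\leq n^{CL}$. Replace each integral by the polynomial of Lemma~\ref{lem:cone}(ii), with $J$ a large constant multiple of $L$. For $n\geq\ell^C$ the total error is at most $\frac12n^{-\ell}$.

Since $0\leq Q(t)\leq1$, we have found a Laurent polynomial $P_\gamma$ satisfying the required inequality. It has no negative powers, because $Q(t)F_\gamma(n)$ stays bounded as $n\to\infty$.
\end{proof}

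In particular there are unique linear functionals $u_0,\dots,u_M$ on $\bC[\Gamma]$ with $F_X(n)=\sum_{j\leq M}u_j(X)t^j+O(t^{M+1})$. The next lemma makes this uniform. We write $\|X\|_1$ and $\|X\|_2$ for the norms of the sequence of coefficients of $X$.

\begin{lem}\label{lem:markov}
Let $X$ be supported on elements of length at most $\ell$, where $\ell\geq2$. Suppose that $\|X\|_1\leq2^\ell$ and that $X$ has norm at most one in every unitary representation. Then $|u_j(X)|\leq\ell^C$ for each $j$, and for all $n\geq2$,
\[
\Bigl|F_X(n)-\sum_{j=0}^Mu_j(X)t^j\Bigr|\leq\ell^Ct^{M+1}.
\]
\end{lem}

\begin{proof}
Apply Proposition~\ref{prop:poly} with $\ell+2$ in place of $\ell$. We get a polynomial $P$ with $|QF_X-P|\leq n^{-2}$ for $n\geq n_1$, where $n_1\leq\ell^C$. Let $D\leq\ell^C$ bound the degrees of $P$ and $Q$, and put $t_1=n_1^{-1/M}$. By enlarging $n_1$ we may assume that $n_1\geq4D^2$ and that $\frac12\leq Q\leq1$ on $[0,t_1]$.

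Since $|F_X(n)|\leq\Omega_n$, we have $|P|\leq C$ at the points $n^{-1/M}$ with $n\geq n_1$. Every point of $[0,t_1]$ is within $t_1/n_1$ of one of these. Markov's inequality states that $\sup|P'|\leq(2D^2/t_1)\sup|P|$ on this interval. Hence $\sup|P|\leq C+\frac12\sup|P|$, and so $\sup|P|\leq2C$.

Applying Markov's inequality repeatedly to $P$ and to $Q$, we see that $P/Q$ and its first $M+1$ derivatives are bounded by $\ell^C$ on $[0,t_1]$. Since $n^{-2}\leq t^{M+1}$, the first Taylor coefficients of $P/Q$ at zero are the $u_j(X)$. Taylor's theorem gives both claims for $n\geq n_1$. For $n<n_1$ we have $t\geq\ell^{-C}$, and the inequality holds after enlarging $C$.
\end{proof}

\begin{cor}\label{cor:u}
For $j\leq M$ and $\gamma$ of length at most $\ell$, where $\ell\geq2$, we have $|u_j(\gamma)|\leq\ell^C$. If $\gamma$ is regular then $u_j(\gamma)=0$.
\end{cor}

\begin{proof}
The first claim is the case $X=\gamma$ of the lemma. If $\gamma$ is regular, Proposition~\ref{prop:vanish} with $\mu=(1)$ gives $\bE[\Tr\pi_n(\gamma)]\to0$. Hence $F_\gamma(n)=o(t^M)$.
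\end{proof}

\subsection{Special elements}

For proper powers the argument below is that of \cite{CGTV,MPV}. The reduction to nonnegative coefficients is due to Magee and de la Salle \cite{MdlS}.

\begin{prop}\label{prop:special}
Let $X\in\bC[\Gamma]$ and let $X^p(\gamma)$ be the coefficient of $\gamma$ in $X^p$. Then
\[
\limsup_{p\to\infty}\Bigl(\sum_{\gamma\ \mathrm{special}}|X^p(\gamma)|\Bigr)^{1/p}\leq\red X .
\]
\end{prop}

\begin{proof}
Fix $o\in\bH^2$ and $D$ such that every point is within distance $D$ of $\Gamma o$. Let $T$ be the finite set of $v\in\Gamma$ with $d(o,vo)\leq2D$.

We first show that each special $\gamma$ is a product $g_1\cdots g_6$, where $(g_1,\dots,g_6)$ has one of the forms
\begin{equation}\label{eq:forms}
(b,\ h,\ h,\ h^{j-2},\ 1,\ b^{-1})\qquad\text{or}\qquad(b,\ hv,\ h^{-1},\ h'v',\ h'^{-1},\ b^{-1}).
\end{equation}
In the first form $j\geq2$ and $h$ has infinite order, and in the second $v,v'\in T$. Moreover the points $z_i=g_1\cdots g_io$ will satisfy
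\begin{equation}\label{eq:straight}
\sum_{i=1}^6d(z_{i-1},z_i)\leq d(o,\gamma o)+C .
\end{equation}

This is trivial for $\gamma=1$. If $\gamma$ is a rotation about $z$, choose $b$ with $d(bo,z)\leq D$, and use the second form with $v=b^{-1}\gamma b$ and $h=h'=v'=1$. The angle of rotation is bounded away from zero, so $2d(o,z)\leq d(o,\gamma o)+C$, which gives \eqref{eq:straight}.

Now let $\gamma$ have infinite order. Let $z$ be the point of its axis nearest to $o$, and choose $b$ with $d(bo,z)\leq D$. The translation length $l$ of $\gamma$ is bounded below, and
\[
\cosh d(o,\gamma o)\geq\cosh^2d(o,z)\,(\cosh l-1).
\]
So the broken geodesic through $o,z,\gamma z,\gamma o$ has length at most $d(o,\gamma o)+C$. It is therefore enough to make $z_1,\dots,z_5$ lie within $D$ of points that occur in this order on the segment $[z,\gamma z]$. If $\gamma=g^j$ with $j\geq2$, use the first form with $h=b^{-1}gb$.

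Otherwise the stabiliser of the axis is dihedral. Give the axis a coordinate with $z=0$ and $\gamma z=l$. There is a half-turn $\sigma\in\Gamma$ about a point $w\in[0,l/2]$. Then $\sigma'=\sigma\gamma$ is the half-turn about $w-l/2$, and $\gamma=\sigma\sigma'$. Choose $h$ and $h'$ so that $bho$ and $bh'o$ are within $D$ of the centres of $\sigma$ and $\sigma'$. Put $v=(bh)^{-1}\sigma bh$ and $v'=(bh')^{-1}\sigma'bh'$. This gives the second form, and $z_1,\dots,z_5$ are within $D$ of the points $0\leq w\leq2w\leq w+l/2\leq l$.

Next let $Y_1,\dots,Y_p$, where $p\geq2$, have nonnegative coefficients and support in a fixed ball. We claim that
\begin{equation}\label{eq:pos}
\sum_{\gamma\text{ special}}(Y_1\cdots Y_p)(\gamma)\leq p^C\prod_i\red{Y_i},
\end{equation}
where the constants now depend also on the ball. A term of $(Y_1\cdots Y_p)(\gamma)$ gives a path from $o$ to $\gamma o$ with $p$ steps of bounded length. By \eqref{eq:straight}, each $z_i$ is at bounded distance from the geodesic $[z_{i-1},z_6]$. A geodesic in $\bH^2$ lies within $C\log(2+l')$ of any path of length $l'$ with the same ends \cite[Proposition III.H.1.6]{BH}. Applying this five times, we see that the path comes within $C\log p$ of $z_1,\dots,z_5$, in this order.

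So the product can be cut into six consecutive blocks $\Pi_1,\dots,\Pi_6$ whose increments are $w_{i-1}^{-1}g_iw_i$. Here $w_0=w_6=1$, and the other $w_i$ move $o$ by at most $C\log p$. There are at most $p^C$ choices for the cuts, the $w_i$, the elements $v,v'$ and the exponent $j\leq Cp$. For each choice we must bound the sum of
\[
\prod_{i=1}^6\Pi_i(w_{i-1}^{-1}g_iw_i)
\]
over the variables $b,h$, or $b,h,h'$, in \eqref{eq:forms}. In the first form we bound the fourth and fifth factors by $\|\Pi_4\|_2$ and $\|\Pi_5\|_2$. After this, in either form, each variable occurs in exactly two factors, and their arguments are bijective functions of it. By the Cauchy--Schwarz inequality the sum is at most $\prod\|\Pi_i\|_2\leq\prod\red{Y_i}$. This proves \eqref{eq:pos}.

Finally let $|X|$ be obtained from $X$ by taking absolute values of coefficients. Fix $q\geq2$ and put $Y=|X^q|$. If $p=aq+a'$ with $0\leq a'<q$, then $|X^p|\leq Y^a|X|^{a'}$ coefficientwise. By \eqref{eq:pos} the upper limit in the proposition is at most $\red Y^{1/q}$. Hyperbolic groups have the rapid decay property \cite{dlH}: an element $Y$ supported in the ball of radius $\ell\geq2$ satisfies $\red Y\leq\ell^C\|Y\|_2$. Hence
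\[
\red Y\leq q^C\|X^q\|_2\leq q^C\red X^q,
\]
with $C$ depending on $X$ but not on $q$. Now let $q\to\infty$.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{thm:main}
Let $\Gamma$ be a cocompact Fuchsian group, possibly with torsion and possibly containing orientation-reversing elements. Let $\psi$ be uniformly distributed in $\Hom(\Gamma,S_n)$. Then for every $X\in\bC[\Gamma]$,
\[
\|\pi_n(X)\|\longrightarrow\red X\quad\text{in probability as }n\to\infty.
\]
\end{thm}

\begin{proof}
We begin with the upper bound. By passing to $X^*X$ and rescaling, we may assume that $X$ is self-adjoint and $\|X\|_1=1$. Let $T_q$ be the $q$--th Chebyshev polynomial. The element $T_q(X)$ has norm at most one in every unitary representation, and $\|T_q(X)\|_1\leq3^q$. So Lemma~\ref{lem:markov} applies to it with $\ell=O(q+1)$.

A smooth function $h$ on $\bR$ has an expansion $\sum h_qT_q$ on $[-1,1]$, where $|h_q|\leq C_N(1+q)^{-N}\|h\|_{C^N[-1,1]}$ for every $N$. Therefore
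\[
\nu_j(h)=\sum_qh_q\,u_j(T_q(X))
\]
defines a distribution supported in $[-1,1]$. Summing the inequalities of Lemma~\ref{lem:markov} gives
\begin{equation}\label{eq:smooth}
\frac{\Omega_n}n\,\bE\bigl[\Tr h(\pi_n(X))\bigr]=\sum_{j=0}^M\nu_j(h)t^j+O(t^{M+1}).
\end{equation}

The $p$--th moment of $\nu_j$ is $u_j(X^p)$. Put $\rho=\red X$. By Corollary~\ref{cor:u} and Proposition~\ref{prop:special} we have $\limsup|u_j(X^p)|^{1/p}\leq\rho$. A compactly supported distribution whose moments satisfy this bound is supported in $[-\rho,\rho]$ (see \cite[Section 4]{CGTV}).

Given $\eps>0$, choose a smooth $h\geq0$ that vanishes near $[-\rho,\rho]$ and equals one outside $(-\rho-\eps,\rho+\eps)$. All the $\nu_j(h)$ vanish, and $nt^{M+1}=t$. So \eqref{eq:smooth} gives
\[
\mathbb P\bigl(\|\pi_n(X)\|\geq\rho+\eps\bigr)\leq\bE\bigl[\Tr h(\pi_n(X))\bigr]=O(n^{-1/M}).
\]

For the lower bound, take any subsequence of the integers. It has a further subsequence along which, almost surely, $\limsup\|\pi_n(X)\|\leq\red X$ for all $X$ with coefficients in $\mathbb Q(i)$, and hence for all $X$. The $\pi_n$ then define a unital $*$--homomorphism
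\begin{equation}\label{eq:hom}
C^*_{\mathrm{red}}(\Gamma)\longrightarrow\prod M_{n-1}(\bC)\Big/\bigoplus M_{n-1}(\bC).
\end{equation}
The group $\Gamma$ is hyperbolic and nonelementary. It has no nontrivial finite normal subgroup, since $\Gamma$ would fix the unique fixed point of such a subgroup. Hence $C^*_{\mathrm{red}}(\Gamma)$ is simple \cite{AM}, and \eqref{eq:hom} is isometric. This says that $\limsup\|\pi_n(X)\|=\red X$. The same holds along every further subsequence, so the limit exists. Convergence in probability follows.
\end{proof}

The passage to the Laplacian is of the kind introduced in \cite{HM}. Let $\cO_\psi$ be the cover defined by $\psi$.

\begin{cor}\label{cor:gap}
Let $\eps>0$. With probability tending to one, the Laplacians of $\cO_\psi$ and $\cO$ have the same eigenvalues in $[0,\frac14-\eps]$, with the same multiplicities.
\end{cor}

\begin{proof}
The new eigenvalues are those of the Laplacian on $\pi_n$--equivariant functions on $\bH^2$. Consider the operator that integrates over balls of radius one. It multiplies an eigenfunction of eigenvalue $\xi$ by a number $H(\xi)$. The function $H$ is strictly decreasing on $[0,\frac14]$, and $H(\frac14)$ is the norm of the operator on $L^2(\bH^2)$.

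After restriction to a compact fundamental domain, the operator on equivariant functions is a finite sum $\sum K_\gamma\ot\pi_n(\gamma)$, with compact operators $K_\gamma$ independent of $n$. Replacing $\pi_n$ by the regular representation gives the operator on $L^2(\bH^2)$. The map \eqref{eq:hom} remains isometric after tensoring with matrices, and the $K_\gamma$ are norm limits of finite matrices. So the norm of $\sum K_\gamma\ot\pi_n(\gamma)$ tends to $H(\frac14)$ in probability. A new eigenvalue in $[0,\frac14-\eps]$ would make this norm at least $H(\frac14-\eps)$.
\end{proof}

\subsection{Nonorientable surfaces}

Let $\Gamma=\langle x_1,\dots,x_k\mid x_1^2\cdots x_k^2\rangle$ with $k\geq3$. Every nontrivial element is $\gamma^q$ for a regular $\gamma$ and some $q\geq1$, so Theorem~\ref{thm:poisson} describes the short cycles of all of them. In particular $\bE[\fix\psi(\gamma^q)]$ tends to the number of divisors of $q$. This is the nonorientable counterpart of the theorem of Magee and Puder.

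The one-sided curve $x_1$ can be computed exactly. Let $c(\lambda)$ be the number of removable boxes of $\lambda$. The mean of $\fix(g)\chi_\lambda(g^2)$ on $S_n$ equals the mean of $\chi_\lambda(g^2)$ on $S_{n-1}$, which is $c(\lambda)$. Each of the other crosscaps contributes $1/d_\lambda$. Thus
\[
\bE[\fix\psi(x_1)]=\frac{\sum_\lambda c(\lambda)\,d_\lambda^{2-k}}{\sum_\lambda d_\lambda^{2-k}}=1+(1+o(1))\,n^{2-k}.
\]
Here there is a single face, of area $2\pi(k-2)$, so the exponent in Proposition~\ref{prop:area} is attained. For the Klein bottle, where $k=2$ and $A=0$, the quotient is the mean number of distinct parts of a partition of $n$. This is unbounded, so the assumption that $\cO$ is hyperbolic cannot be dropped.

\subsection{Triangle groups}

Let $k=0$ and $s=3$. A homomorphism $\psi$ is now a pair of permutations with $g_1^{m_1}=g_2^{m_2}=(g_1g_2)^{m_3}=1$, that is, a labelled dessin d'enfant of type $(m_1,m_2,m_3)$. Theorem~\ref{thm:main} shows that the Schreier graph of a random such pair is an asymptotically optimal expander. With probability tending to one, its nontrivial eigenvalues exceed the spectral radius of the Cayley graph of $\Gamma$ by $o(1)$ at most in modulus.

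The convergence can be very slow. We have $|\Hom(\Gamma,S_n)|=Z_n\,(n!)^{k-1}\prod\tau_n^+$, with one factor for each cone point. By \eqref{eq:ratio}, the expected number of points fixed by all of $\Gamma$ is therefore asymptotic to $n^{-A}$. For the $(2,3,7)$ triangle group this is $n^{-1/42}$.

We have not determined the limit laws of rotations or of products of two half-turns, since strong convergence does not require them. Groups containing reflections are also left untreated.

\begin{thebibliography}{99}

\bibitem{AN} A. Alexeevski and S. Natanzon, \emph{Noncommutative two-dimensional topological field theories and Hurwitz numbers for real algebraic curves}, Selecta Math. 12 (2006).

\bibitem{AM} G. Arzhantseva and A. Minasyan, \emph{Relatively hyperbolic groups are $C^*$--simple}, J. Funct. Anal. 243 (2007).

\bibitem{BC} C. Bordenave and B. Collins, \emph{Eigenvalues of random lifts and polynomials of random permutation matrices}, Ann. of Math. 190 (2019).

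\bibitem{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer (1999).

\bibitem{CGTV} C.-F. Chen, J. Garza-Vargas, J. Tropp and R. van Handel, \emph{A new approach to strong convergence}, arXiv:2405.16026.

\bibitem{dlH} P. de la Harpe, \emph{Groupes hyperboliques, alg\`ebres d'op\'erateurs et un th\'eor\`eme de Jolissaint}, C. R. Acad. Sci. Paris 307 (1988).

\bibitem{HMT} W. Hide, D. Macera and J. Thomas, \emph{Spectral gap with polynomial rate for random covering surfaces}, preprint (2025).

\bibitem{HM} W. Hide and M. Magee, \emph{Near optimal spectral gaps for hyperbolic surfaces}, Ann. of Math. 198 (2023).

\bibitem{LS} M. Liebeck and A. Shalev, \emph{Fuchsian groups, coverings of Riemann surfaces, subgroup growth, random quotients and random walks}, J. Algebra 276 (2004).

\bibitem{Mac} I. G. Macdonald, \emph{Symmetric functions and Hall polynomials}, second edition, Oxford University Press (1995).

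\bibitem{MNP} M. Magee, F. Naud and D. Puder, \emph{A random cover of a compact hyperbolic surface has relative spectral gap $\frac3{16}-\eps$}, Geom. Funct. Anal. 32 (2022).

\bibitem{MP} M. Magee and D. Puder, \emph{The asymptotic statistics of random covering surfaces}, Forum Math. Pi 11 (2023).

\bibitem{MPV} M. Magee, D. Puder and R. van Handel, \emph{Strong convergence of uniformly random permutation representations of surface groups}, arXiv:2504.08988.

\bibitem{MdlS} M. Magee and M. de la Salle, \emph{Strong asymptotic freeness of Haar unitaries in quasi-exponential dimensional representations}, arXiv:2409.03626.

\bibitem{Maoz} Y. Maoz, \emph{Asymptotic independence for random permutations from surface groups}, preprint (2023).

\bibitem{Muller} T. M\"uller, \emph{Finite group actions and asymptotic expansion of $e^{P(z)}$}, Combinatorica 17 (1997).

\bibitem{MS} T. M\"uller and J.-C. Schlage-Puchta, \emph{Character theory of symmetric groups, subgroup growth of Fuchsian groups, and random walks}, Adv. Math. 213 (2007).

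\bibitem{Nica} A. Nica, \emph{On the number of cycles of given length of a free word in several random permutations}, Random Structures Algorithms 5 (1994).

\bibitem{PZ} D. Puder and T. Zimhoni, \emph{Local statistics of random permutations from free products}, Int. Math. Res. Not. (2024).

\bibitem{TT} V. Turaev and P. Turner, \emph{Unoriented topological quantum field theory and link homology}, Algebr. Geom. Topol. 6 (2006), 1069--1093.

\bibitem{Witten} E. Witten, \emph{On quantum gauge theories in two dimensions}, Comm. Math. Phys. 141 (1991).

\end{thebibliography}

\end{document}
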